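\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ex}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\cost}{cost}

\title[Euclidean FPP below the exponent $1/3$]{Euclidean first-passage percolation and the Fermat distance: exponents below $1/3$ and $2/3$ in dimension three and higher}
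\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the cheapest path between two points through a Poisson sample in $\R^d$, where a step of length $\ell$ costs $\ell^\alpha$ and $\alpha>1$. In the plane, the KPZ exponents for the cost and for the wandering of this path are $1/3$ and $2/3$. We prove that in every dimension $d\ge3$ both exponents are strictly smaller. For uniform samples, the sample Fermat distance therefore converges polynomially faster than $n^{-2/(3d)}$. The proof writes the derivative of a covariance as the mean of a vector attached to the points where two geodesics meet, and shows that this vector forgets its direction across scales.
\end{abstract}

\maketitle

\section{Introduction}

This article deals with the following question.

\begin{quotation}
How accurately does the cheapest path through a random sample estimate the Fermat distance, and how does the answer depend on the dimension?
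\end{quotation}

Groisman, Jonckheere and Sapienza \cite{GJS} proposed the sample Fermat distance as a tool for distance learning and proved its consistency (see also \cite{HDH}). Its error is governed by the Euclidean first-passage percolation of Howard and Newman \cite{HN1,HN2}. In that model the passage time over a distance $n$ is expected to fluctuate like $n^{\chi}$, and the geodesic to wander like $n^{\xi}$. The Kardar--Parisi--Zhang (KPZ) values in the plane are $\chi=1/3$ and $\xi=2/3$. No exact values are known for $d\ge3$. Simulations of growth models suggest smaller ones, with $\chi\approx0.24$ for $d=3$ \cite{PP}. We prove that they are indeed smaller.

\begin{itemize}
\item \emph{Fluctuations.} For $d\ge3$, the random and the non-random fluctuations of the passage time are $O(n^\chi)$ for some $\chi<1/3$.
\item \emph{Geodesics.} Geodesics stay within $n^\xi$ of a straight line for some $\xi<2/3$.
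\item \emph{Rate of convergence.} For $n$ uniform points, the error of the sample Fermat distance is $O(n^{-2/(3d)-c})$ for some $c>0$.
\end{itemize}

The idea is as follows. Take two passage times over parallel segments at distance $z$. The derivative in $z$ of their covariance is the mean of a vector of size about one, which is attached to the points where the two geodesics merge or split. Bounding this vector by its size gives the exponent $1/3$. For $d\ge3$ one can do better, because the configuration near such a point can be turned about the direction of travel. We show that this can be done independently at order $\log n$ scales, \emph{without changing either passage time}. The mean of the vector is then polynomially small.

\subsection*{Related work}
Howard and Newman \cite{HN2} proved $\chi\le1/2$ and $\xi\le3/4$, and Bernstein, Damron and Greenwood \cite{BDG} gained a logarithm in the variance. For rotationally invariant Riemannian models, the bound $\chi<1/2$ is due to Basu, Sidoravicius and Sly \cite{BSS2} in the plane and to Armstrong and Bou-Rabee \cite{AB} in every dimension. Sharp \emph{planar} results have recently been announced. Spece \cite{Sp} describes two unrefereed drafts that claim variance of order $n^{2/3}$ for a planar Riemannian model, and \cite{BYZ} announces planar KPZ universality. We have not seen those manuscripts and use nothing from them. We claim no priority for the exponent $1/3$ itself, nor for the identity in Proposition \ref{ppn:identity}, of which they may contain a version. The contribution here is the strict inequality for $d\ge3$, which to our knowledge has not been proved for any short-range first-passage model in dimension three.

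Several tools are borrowed. The use of a regularized fluctuation scale and the chaining in Section \ref{sec:scale} follow \cite{BSS1,AB}. Conditioning on a geodesic and surrounding it with barriers through the FKG inequality is standard in last-passage percolation \cite{BG}. Obtaining a power law from small rotations on many scales is the idea of Mermin--Wagner and McBryan--Spencer \cite{MS}. A different argument of Mermin--Wagner type was used for first-passage percolation in \cite{DEP}.

\section{Definitions and main results}

Let $Q\subset\R^d$ be nonempty and locally finite, and call its elements \emph{particles}. A \emph{path} is a finite sequence $\pi=(q_1,\dots,q_k)$ of particles. Its \emph{chord} is $q_k-q_1$, and $\cost(\pi)=\sum_j|q_{j+1}-q_j|^\alpha$.

\begin{defn}
The \emph{sample Fermat distance} $D_Q(x,y)$ is the least cost of a path from the particle nearest to $x$ to the particle nearest to $y$. A minimizing path is a \emph{geodesic}.
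\end{defn}

Throughout, $d\ge3$, $\alpha>1$, and $\omega$ is a Poisson process of intensity one. We write $D=D_\omega$ and $D_r=D(0,re_1)$. The time constant $\mu=\lim_r\E D_r/r=\inf_r\E D_r/r$ is positive and finite \cite{HN1}.

\subsection{Fluctuations}

\begin{thm}\label{thm:main}
There is $\chi=\chi(d,\alpha)<1/3$ such that, for every $q\ge1$ and $n\ge1$,
\[
\big(\E|D_n-\mu n|^q\big)^{1/q}\le C_q\,n^{\chi}.
\]
In particular $\Var D_n\le Cn^{2\chi}$ and $0\le\E D_n-\mu n\le Cn^\chi$.
\end{thm}

\begin{rem}
The gap $1/3-\chi$ given by the proof is not explicit, and we do not determine the true exponent.
\end{rem}

\subsection{Geodesics}

\begin{cor}\label{cor:wander}
There is $\xi<2/3$ such that, for every $q$, the geodesic from $0$ to $ne_1$ leaves the $n^\xi$-neighborhood of the segment $[0,ne_1]$ with probability $O(n^{-q})$.
\end{cor}

\subsection{Rate of convergence}

\begin{cor}\label{cor:rate}
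There is $c>0$ with the following property. Let $S\subset\R^d$ be bounded, open and convex, let $Q_n$ consist of $n$ independent uniform points of $S$, and put $\beta=(\alpha-1)/d$. For every compact $S'\subset S$, almost surely
\[
\sup_{x,y\in S'}\Big|n^\beta D_{Q_n}(x,y)-\mu|S|^{\beta}|x-y|\Big|=O\big(n^{-\frac{2}{3d}-c}\big).
\]
\end{cor}

\subsection{Known results and conventions}\label{sec:known}
We write $y=(y_1,y_\perp)$ and call $y_1$ \emph{time}. The vertex of a path \emph{at} a given time is its first vertex with at least that time. Fix $\eps=10^{-5}$.

The stretched exponential bound of \cite[Theorem 2.2]{HN2} for deviations larger than $r^{1/2+\eps}$ gives
\begin{equation}\label{eq:HN}
\|D_r-\mu r\|_q\le C_q\,r^{3/5}\qquad(r\ge1,\ q\ge1).
\end{equation}
The supremum of $D$ over a unit ball has all moments. Almost surely, self-avoiding paths with different edge sets have different costs, so geodesics are unique.

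Let $\cO_n$ be the event that every ball of radius $\log n$ centered in $B(0,n^2)$ contains a particle, and that $|D(y,y')-\mu|y-y'||\le n^\eps(1\vee|y-y'|)^{3/5}$ for all $y,y'\in B(0,n^2)$. By \eqref{eq:HN} and a union bound, $\P(\cO_n^c)=O(n^{-q})$ for every $q$. On $\cO_n$, geodesics between points of $B(0,100n)$ have edges of length $O(\log n)$, since a longer edge is improved by inserting a particle. If the ends of such a geodesic are at distance $\ell\ge n^{1/300}$, it stays within $O(n^\eps\ell^{4/5})$ of the segment joining them.

To \emph{localize} a quantity to a region means to compute it in a Poisson process that equals $\omega$ in the region and is independent elsewhere. This preserves its law, and quantities localized to disjoint regions are independent. The value is unchanged if the relevant geodesics of both processes stay well inside the region.

We use the Mecke formula and the Harris--FKG inequality, which says that decreasing functions of a Poisson process are positively correlated \cite[Theorems 4.4 and 20.4]{LP}. Here is one consequence of the Mecke formula.
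\begin{itemize}
\item[(G)] Given one or several geodesics between deterministic endpoints, the remaining particles form a Poisson process conditioned on a decreasing event.
\end{itemize}
The event is that the given paths are optimal. We apply (G) only when the endpoints themselves are vertices of the paths.

\subsection{Organization of the paper}
Section \ref{sec:scale} defines the fluctuation scale and constructs barriers. Section \ref{sec:cov} proves the covariance identity and deduces the main results from one estimate, Proposition \ref{ppn:key}. Section \ref{sec:branch} describes two geodesics near a point where they meet. Section \ref{sec:turn} proves Proposition \ref{ppn:key}, using a lemma proved in Section \ref{sec:bend}.

\section{The fluctuation scale}\label{sec:scale}

Fix $p$ large, depending only on $d$. Any larger value works too, and constants may depend on $d,\alpha,p$. Put
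\[
\Phi(s)=\|D_s-\mu s\|_p,\qquad \sigma(r)=\sup_{s\ge1}\Phi(s)\min\{(r/s)^{1/4},(r/s)^{3/4}\},\qquad W(r)=\sqrt{r\sigma(r)}.
\]
For $1\le r\le r'$ we have $\Phi(r)\le\sigma(r)\le Cr^{3/5}$ and
\begin{equation}\label{eq:growth}
(r'/r)^{1/4}\le\sigma(r')/\sigma(r)\le(r'/r)^{3/4}.
\end{equation}
Call $s$ a \emph{contact length} if $\sigma(s)=\Phi(s)$. Since $\Phi$ is continuous, \eqref{eq:HN} shows that the supremum is attained, and any maximizer is a contact length.

\begin{lem}\label{lem:unif}
For $r\ge1$ there is $Z_r\ge1$ with $\|Z_r\|_p\le C$ such that, for all $y,y'\in B(0,100r)$ and $\ell=1\vee|y-y'|$,
\begin{equation}\label{eq:unif}
\big|D(y,y')-\mu|y-y'|\big|\le Z_r\,\sigma(\ell)\Big[\frac r\ell\Big(1+\frac{|y_\perp|+|y'_\perp|}{W(r)}\Big)\Big]^\eps.
\end{equation}
\end{lem}

\begin{proof}
Let $\ell$ be large and $A=\{\ell/4\le y_1\le4\ell,\ |y_\perp|\le W(\ell)\}$. For $y\in A$, let $y^{(i)}$ be the point of the grid $2^{-i}(\frac{\ell}{100}\Z\times W(\ell)\Z^{d-1})$ nearest to $(1-2^{-i})y$. Stop when $2^{-i}\ell\in[10,20)$. The step $v=y^{(i+1)}-y^{(i)}$ has $v_1\asymp2^{-i}\ell$ and $|v|-v_1\le C2^{-i}\sigma(\ell)$, and there are at most $C2^{di}$ possible pairs. So the maximum over these pairs of $|D(y^{(i)},y^{(i+1)})-\mu v_1|$ has $L^p$ norm at most $C2^{di/p-i/4}\sigma(\ell)$. The last step, to $y$, has bounded length and contributes $C\ell^{d/p}$. Summing gives
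\[
\big\|\sup_{y\in A}(D(0,y)-\mu y_1)_+\big\|_p\le C\sigma(\ell).
\]

Now let $y$ range over $\{|y_1|\le\ell/10,\ |y_\perp|\le W(\ell)\}$, and $y'$ over its translate by $\ell'e_1$, where $0.9\ell\le\ell'\le3\ell$. The triangle inequality through $\ell'e_1/2$ bounds $D(y,y')$ from above. The inequality
\[
D(y,y')\ge D(-\ell e_1,(\ell+\ell')e_1)-D(-\ell e_1,y)-D(y',(\ell+\ell')e_1)
\]
bounds it from below. Hence the supremum of the left side of \eqref{eq:unif} over this pair of boxes has norm at most $C\sigma(\ell)$.

Finally, consider the pairs with $\ell\le|y-y'|\le2\ell$ and $|y_\perp|,|y'_\perp|\le uW(r)$, where $u\ge1$. They are covered by $C(ur/\ell)^{2d+2}$ rigid images of such pairs of boxes: take the centers in a net with spacing $cW(\ell)$ in space and $c\ell W(\ell)/(uW(r))$ in time. For bounded $\ell$ use unit balls instead. Take $p>(2d+2)/\eps$ and sum over dyadic $\ell$ and $u$.
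\end{proof}

A vertex $y$ of the geodesic from $0$ to $re_1$ satisfies $D(0,y)+D(y,re_1)=D_r$. So \eqref{eq:unif} gives, on $\cO_r$,
\begin{equation}\label{eq:tube}
|y_\perp|\le CZ_r^{1/(2-\eps)}\,W(r).
\end{equation}

Given $s$ and small constants $c_0,\eta$, let $A=\{|y_1-2\eta s|\le\eta s,\ |y_\perp|\le\eta W(s)\}$, and let $A'$ be its reflection in $\{y_1=s/2\}$. There is an \emph{obstacle} if every path from a particle $y\in A$ to a particle $y'\in A'$ costs at least $\mu|y-y'|+c_0\sigma(s)$. This is a decreasing event. By a rigid motion we can place it at any two points at distance $\bar s=(1-4\eta)s$, which become the centers of $A$ and $A'$.

\begin{lem}\label{lem:contact}
There are $c_0,\eta,c,m_0>0$ such that, for every large contact length $s$:
\begin{enumerate}[\rm(i)]
\item an obstacle occurs with probability at least $c_0$;
\item $\Var D_s\ge c\,\sigma(s)^2$;
\item $\sigma(s/m_0)>m_0^{-3/4}\sigma(s)$.
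\end{enumerate}
\end{lem}

\begin{proof}
(i) We first show that $\|D_s-\mu s\|_{p+1}\le C\sigma(s)$. Deviations larger than $s^{1/2}\sigma(s)$ occur only on $\cO_s^c$ and are negligible. For $1\le x\le s^{1/2}$, put $m=\lceil x^{1/10}\rceil$ and $\rho=s/m$. Let $X_i$ be the supremum of $|D(y,y')-\mu|y-y'||$ over points whose times are within $\rho/10$ of $(i-1)\rho$ and $i\rho$, and which lie within $\rho\wedge xW(s)$ of the axis. By \eqref{eq:unif}, $X_i\le CZ_sx^{-1/50}\sigma(s)$.

Cut the segment, and then the geodesic, at the times $i\rho$. By \eqref{eq:tube} we get $|D_s-\mu s|\le\sum_iX_i$ outside an event of probability $Cx^{-3p/2}$. If this sum exceeds $x\sigma(s)$, then either some $X_i$ exceeds $x\sigma(s)/6$, or two of them, with indices at least $3$ apart, exceed $x\sigma(s)/(2m)$. After localizing to time slabs, those two are independent. Therefore
\[
\P(|D_s-\mu s|>x\sigma(s))\le Cx^{-3p/2}+Cx^{-1.02p}+Cm^2x^{-1.8p}\le Cx^{-p-2},
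\]
which proves the claim.

At a contact length, H\"older's inequality now gives $\E|D_s-\mu s|\ge c\sigma(s)$. Since $\E D_s\ge\mu s$, there is $c_0>0$ with $\P(D_s\ge\mu s+3c_0\sigma(s))\ge2c_0$. For $y\in A$ and $y'\in A'$, the triangle inequality and \eqref{eq:unif} give
\[
D(y,y')-\mu|y-y'|\ge D_s-\mu s-CZ_s\eta^{1/5}\sigma(s).
\]
Hence
\begin{equation}\label{eq:obst}
\P(\text{obstacle})\ge\P(D_s\ge\mu s+2c_0\sigma(s))-C\eta^{p/5},
\end{equation}
and (i) holds for every small $\eta$.

(ii) Suppose that $\Var D_s/\sigma(s)^2\to0$ along contact lengths tending to infinity. Then the probability on the right of \eqref{eq:obst} tends to one. Fix $m$. With probability at least $3/4$, the geodesic from $0$ to $mse_1$ stays within $CW(ms)$ of its segment. The pairs at distance $\bar s+O(\log s)$ in this region are covered by $C(m)\eta^{-2d}$ placements of $(A,A')$. For small $\eta$ and large $s$, all these obstacles occur with probability at least $3/4$.

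Cut $m$ consecutive pieces with chords of length $\bar s+O(\log s)$ from the geodesic, and apply \eqref{eq:unif} to the remainder. With probability at least $1/2$,
\[
D_{ms}-\mu ms\ge c_0m\sigma(s)-CZ_{ms}\sigma(ms).
\]
For large $m$ this contradicts \eqref{eq:unif}, because $\sigma(ms)\le m^{3/4}\sigma(s)$.

(iii) Fix $m$ and cut space at the times $is/m$, $0<i<m$. Resample the $i$-th part, and mark the new quantities with a prime. Let $y,y'$ be the vertices of the old geodesic at the times $(i-2)s/m$ and $(i+1)s/m$, or the endpoints $0$ and $se_1$ when these times are not in $(0,s)$. When both configurations satisfy $\cO_s$,
\[
D_s'-D_s\le D'(y,y')-D(y,y')\le C(Z_s+Z_s')(mZ_s)^\eps\sigma(s/m).
\]
The Efron--Stein inequality gives $\Var D_s\le Cm^{1+2\eps}\sigma(s/m)^2$ for large $s$. Together with (ii), this proves (iii) for a large $m=m_0$.
\end{proof}

Call an integer $j\ge0$ \emph{steep} if $\sigma(2^{j+1})>2^{1/4}\sigma(2^j)$. Call $r=2^j$ \emph{admissible} if, for each integer $1\le k\le\log j$, the interval $[j-100\cdot4^k,j-k]$ contains a steep integer.

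\begin{lem}\label{lem:adm}
For every $m_1$ there is $m_2$ such that each large admissible $r$ has a contact length in $[r/m_2,r/m_1]$. If $n$ is large and $\sigma(n)\ge n^{3/10}$, there is a set $\cJ\subset[n^{0.01},n^{0.98}]$ of at least $\frac1{120}\log_2n$ admissible scales, any two of which differ by a factor at least $2^7$.
\end{lem}

\begin{proof}
Let $j$ be large and steep, and let $s$ attain the supremum defining $\sigma(2^{j+1})$. Steepness forces $s>2^j$. If $s\ge m_02^{j+1}$, then $\sigma(2^{j+1})=(2^{j+1}/s)^{3/4}\sigma(s)$, and \eqref{eq:growth} contradicts Lemma \ref{lem:contact}(iii). So $s\asymp2^j$, which gives the first assertion.

Put $L=\log_2n$. By \eqref{eq:growth} there are at least $L/10-O(1)$ steep integers $j_1<j_2<\cdots$ below $L$. Since $\sum_i(j_i-j_{i-k})\le kL$, at most $kL/(100\cdot4^k)$ of them have $j_i-j_{i-k}>100\cdot4^k$. So all but $L/200+o(L)$ of the scales $2^{j_i}$ are admissible. Restrict to the stated range and then to one residue class modulo $7$.
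\end{proof}

\subsection*{Rescaled coordinates}
Given a center $x$ and a scale $r$, put $t(y)=(y_1-x_1)/r$ and $w(y)=(y_\perp-x_\perp)/W(r)$. A path $\pi$ with chord $v$ has \emph{duration} $\Delta t=v_1/r$, and its \emph{excess} and \emph{geometric excess} are
\[
\ex(\pi)=\frac{\cost(\pi)-\mu v_1}{\sigma(r)},\qquad g(\pi)=\frac{\mu(|v|-v_1)}{\sigma(r)}\ge0.
\]
Under concatenation, $\ex$ is additive and $g$ is subadditive. A single edge has $\ex\ge g-o(1)$, where $o(1)$ refers to $r\to\infty$. Consider endpoints with $|t|\le20$ and $|w|$ bounded. By Lemma \ref{lem:unif}, geodesics between them satisfy
\begin{equation}\label{eq:resc}
|\ex-g|\le CZ_r\big(|\Delta t|^{1/5}+o(1)\big),
\end{equation}
and the resulting lower bound on $\ex$ holds for all paths.

A path is \emph{$K$-tame} if each of its subpaths has $|\ex|\le K$ and $g\le K$. Such a path has edges of length $o(\sigma(r))$, and its subpaths satisfy
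\begin{equation}\label{eq:tame}
\Delta t\ge-o(1),\qquad|\Delta w|^2\le2K\Delta t/\mu+o(1).
\end{equation}

\begin{lem}[Barriers]\label{lem:barrier}
For all $K,\tau,\Lambda>0$ there is $c>0$ such that the following holds for every large admissible $r$. With probability at least $c$, no $K$-tame path in $\{|t|\le20,|w|\le\Lambda\}$ has duration at least $\tau$. This event is decreasing.
\end{lem}

\begin{proof}
Take a contact length $s\in[r/m_2,r/m_1]$. A bounded number of placements of $(A,A')$ cover all pairs in the region at distance $\bar s+o(\sigma(r))$. By Harris--FKG, all these obstacles occur with probability bounded below. On that event, a tame path of duration $\tau$ would contain $\tau r/(2s)$ consecutive pieces, each with excess at least $c_0(s/r)^{3/4}$. Their total exceeds $K$ if $m_1$ is large.
\end{proof}

\section{The covariance of two passage times}\label{sec:cov}

Let $F$ be the passage time from $0$ to $ne_1$ with these two points added as particles. Define $G=G_z$ in the same way from $ze_2$ to $ze_2+ne_1$. Both are at most $n^\alpha$, and on $\cO_n$ we have $|F-D_n|\le C\log^\alpha n$.

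Let $\gamma,\gamma'$ be the two geodesics and $\Gamma$ the set of their vertices. By uniqueness, their common vertices form a subpath. The ends of this subpath are the \emph{branch points}, and there are at most two of them. For $x\in\omega$, define
\[
V(x,\omega)=\min\{F(\omega\setminus x)-F(\omega),\,G(\omega\setminus x)-G(\omega)\}\,\big(\nabla_xG(\omega)-\nabla_xF(\omega)\big),
\]
where $\nabla_x$ is the gradient in the position of the particle $x$. The first factor vanishes unless $x$ is on both geodesics. The second then vanishes if $x$ has the same neighbors in both. So $V=0$ unless $x$ is a branch point. Moreover $|V|\le Cn^{2\alpha}$ always, and $|V|\le C\log^{2\alpha}n$ on $\cO_n$.

\begin{ppn}\label{ppn:identity}
The function $z\mapsto\Cov(F,G_z)$ is Lipschitz, and its derivative is $\E\sum_{x\in\omega}V_2(x,\omega)$ for almost every $z$.
\end{ppn}

\begin{proof}
The map $z\mapsto G_z$ has a deterministic Lipschitz constant, and $\E G_z$ does not depend on $z$. Moving the endpoints is equivalent to moving all the particles the opposite way, so $\partial_zG_z=-\sum_{x\in\omega}\partial_{x_2}G$. This sum is absolutely integrable, because the diameter of the geodesic has all moments.

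Put $A(x)=F(\omega)-F(\omega\cup x)$ and $A'(x)=G(\omega)-G(\omega\cup x)$. These functions are nonnegative, Lipschitz and compactly supported. By the Mecke formula, the derivative equals
\[
\E\int(F(\omega)-A)\,\partial_2A'\,dx=-\E\int A\,\partial_2A'\,dx.
\]
The function $A\,\partial_2A'-\min(A,A')\,\partial_2(A'-A)$ is the derivative of the Lipschitz function equal to $A^2/2$ where $A\le A'$ and to $AA'-A'^2/2$ elsewhere. So its integral vanishes, and the derivative equals $\E\int\min(A,A')\,\partial_2(A-A')\,dx$. Apply the Mecke formula once more.
\end{proof}

The following estimate is where $d\ge3$ is needed.

\begin{ppn}\label{ppn:key}
There is $\delta>0$ such that, if $n$ is large, $\sigma(n)\ge n^{3/10}$ and $z\ge n^{-1/1000}W(n)$, then
\[
\Big|\E\sum_{x\in\omega}V_2(x,\omega)\Big|\le n^{-\delta}.
\]
\end{ppn}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n$ be a large contact length with $\sigma(n)\ge n^{3/10}$. By Lemma \ref{lem:contact}(ii), $\Var F\ge c\sigma(n)^2$.

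Take $z=\Lambda W(n)$ and localize $F$ and $G_z$ to the two sides of $\{y_2=z/2\}$. By \eqref{eq:tube}, this changes them with arbitrarily small probability when $\Lambda$ is a large constant. The $L^4$ bound on their fluctuations then gives $\Cov(F,G_z)\le\frac12\Var F$.

Integrate the derivative from $0$ to $\Lambda W(n)$. Use the bound $C\log^{2\alpha}n$ below $n^{-1/1000}W(n)$, and Proposition \ref{ppn:key} above it. After decreasing $\delta$, we get
\[
\sigma(n)^2\le Cn^{-\delta}W(n)=Cn^{1/2-\delta}\sigma(n)^{1/2}.
\]
Thus $\sigma(s)\le Cs^\chi$ at every contact length, where $\chi=\max\{3/10,\,1/3-2\delta/3\}$. Since $1/4\le\chi\le3/4$, the definition of $\sigma$ extends this bound to all $r\ge1$. This proves the theorem for $q\le p$.

For $q>p$, define $\sigma$ with $q$ in place of $p$. By Lemma \ref{lem:contact}(ii), at its large contact lengths it is at most $C_q(\Var D_s)^{1/2}\le C_qs^\chi$. We conclude as before.
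\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:wander} and \ref{cor:rate}]
Fix $\chi'\in(\chi,1/3)$. By Theorem \ref{thm:main} and a union bound, outside an event of probability $O(R^{-q})$ we have $|D(y,y')-\mu|y-y'||\le R^{\chi'}$ on $B(0,10R)$. Geodesics between points of $B(0,R)$ then stay within $CR^{(1+\chi')/2}$ of their segments. This proves Corollary \ref{cor:wander}.

Now take $R\asymp n^{1/d}$ and rescale. Geodesics between points of $S'$ stay in $S$, so the bound of Corollary \ref{cor:rate} holds for Poisson samples, with error $O(n^{-(1-\chi')/d})$. Outside an event of summable probability, $Q_n$ can be coupled between Poisson samples of means $n\pm n^{2/3}$. The distance decreases when particles are added, up to the cost of two edges of length $O(n^{-1/d}\log n)$ at the endpoints. Both errors are negligible, and Borel--Cantelli concludes.
\end{proof}

\section{Geodesics near a branch point}\label{sec:branch}

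From now on, $n$ and $z$ are as in Proposition \ref{ppn:key}, $L=\log_2n$, and $\cJ$ is the set from Lemma \ref{lem:adm}. We may assume $z\le10n$, since otherwise the probability that the geodesics meet is negligible.

We will use the following union bound several times. Suppose an event is determined by the particles away from $x$ and has probability $O(n^{-d-2})$ for each fixed $x$. By the Mecke formula, with probability $1-O(n^{-2})$ it occurs for no particle $x\in B(0,20n)$.

\begin{lem}\label{lem:branch}
There are $\lambda\ge1$ and $h\in(0,1/10)$ such that the following holds with probability $1-O(n^{-1})$. For each branch point $x$, at least half of the scales $r\in\cJ$ satisfy, in the coordinates given by $x$ and $r$:
\begin{enumerate}[\rm(a)]
\item $\gamma$ and $\gamma'$ cross $\{|t|\le11\}$ inside $\{|w|\le\lambda\}$, and never go back in time by more than $o(1)$. Their subpaths in $\{|t|\le11\}$ have $\ex\ge-\lambda$, and those in $\{5\le|t|\le8\}$ are $\lambda$-tame.
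\item On each side of $x$, either $\gamma$ and $\gamma'$ coincide for $6\le|t|\le7$, or their $w$-coordinates differ by at least $20h$ at some time with $6.1\le|t|\le6.9$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{A first bound on directions.} Work on $\cO_n\cap\{Z_n\le n^\eps\}$, where the right side of \eqref{eq:unif} is at most $Cn^{3\eps}\sigma(\ell)$. Take a subpath of $\gamma$ whose chord has length $\ell\ge n^{1/300}$, contained in another whose chord has length at most $4\ell$. By additivity of the cost, the angle between the two chords is at most $C(n^{3\eps}\sigma(\ell)/\ell)^{1/2}$. Double repeatedly until the whole path is reached. By \eqref{eq:growth} the angles are summable, and so
\begin{equation}\label{eq:crude}
\text{the chord makes an angle at most }n^{2\eps}W(\ell)/\ell\text{ with }e_1.
\end{equation}
The same holds for $\gamma'$. This controls backtracking. Since $z\ge n^{-1/1000}W(n)$, it also shows that $n^{0.99}\le x_1\le n-n^{0.99}$.

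\emph{Proof of \rm(a).} Let $l_0=\lceil L/200\rceil$ and $l_1=\lfloor0.985L\rfloor$. For $l_0<l<l_1$, let $Y_l\ge1$ be the least constant for which \eqref{eq:unif} holds, with origin $x$ and $r=2^l$, for all pairs on one side of $x$ in
\[
\{2^{l-1}\le|y_1-x_1|\le2^{l+3},\ |y_\perp-x_\perp|\le2^l\}.
\]
Put $Y_{l_0}=Y_{l_1}=n^{10\eps}$ and $Y_j^*=\max_l2^{-|j-l|/16}Y_l$.

The number of scales $2^j\in\cJ$ with $Y^*_j>K_0$ is at most $\sum_{l_0<l<l_1}N_l$, where
\[
N_l=(1+32\log_2(Y_l/K_0))\mathbf 1\{Y_l>K_0\}.
\]
For fixed $x$ and large $K_0$, Lemma \ref{lem:unif} gives $\E2^{pN_l/32}\le2$. After localizing to time slabs, the $N_l$ in each residue class modulo $6$ are independent. So if $p$ is large in terms of $d$, the sum exceeds $|\cJ|/10$ with probability $O(n^{-d-2})$. We may therefore consider only scales $r=2^j$ with $Y_j^*\le K_0$.

Let $u_l$ be $1$ plus the maximum of $|y_\perp-x_\perp|/W(2^l)$ over the vertices of $\gamma$ with $|y_1-x_1|\le2^{l+2}$. Take three vertices $y,y',y''$ of $\gamma$, in this order and on one side of $x$, whose time distances from $x$ are between about $2^l$ and $2^{l+2}$. They satisfy
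\[
|y-y'|+|y'-y''|-|y-y''|\le CY_lu_l\,\sigma(2^l).
\]
So the slopes of $\gamma$ over two consecutive dyadic time intervals differ by at most $C(Y_lu_l)^{1/2}W(2^l)2^{-l}$. On these intervals, $\gamma$ stays within $C(Y_lu_l)^{1/2}W(2^l)$ of its chords. Sum the slope differences down from $l_1$, and then the displacements up from $l_0$, using \eqref{eq:crude} at both ends. By \eqref{eq:growth},
\[
u_i\le C\sum_l2^{-|i-l|/8}(Y_lu_l)^{1/2}.
\]
Hence $U=\max_l2^{-|j-l|/16}u_l$ satisfies $U\le C(K_0U)^{1/2}$, that is, $U\le CK_0$. This bounds $|w|$.

The error in \eqref{eq:unif} for a piece of $\gamma$ in the $l$-th dyadic interval is now at most $CK_0^22^{|j-l|/8}\sigma(2^l)$. The sum over $l\le j+4$ is $O(\sigma(r))$, which gives the lower bound on $\ex$. In $\{5\le|t|\le8\}$ the total excess is bounded and $|\ex-g|\le C$ for every subpath, which gives tameness. The same applies to $\gamma'$.

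\emph{Proof of \rm(b).} For all but $O(1)$ scales, $\gamma$ and $\gamma'$ either coincide or are disjoint on each side of $\{6\le|t|\le7\}$. Fix a side, and take a contact length $s$ with $m=r/s\in[m_1,m_2]$. Cut $\gamma$ between $|t|=6.2$ and $|t|=6.8$ into at least $m/2$ pieces with chords of length $\bar s+O(\log n)$.

Call a piece \emph{cheap} if its cost is at most $\mu|\text{chord}|+c_0\sigma(s)/2$. At the scales kept above, the differences $\cost-\mu|\text{chord}|$ add up to at most $Cm^{3/4}\sigma(s)$, and each is at least $-Cm^\eps\sigma(s)$. So at least $\sqrt m$ pieces are cheap if $m_1$ is large.

Condition on $\gamma$ alone, and fix any vertex of $\gamma$ as $x$. Ask for an obstacle in $\omega\setminus\gamma$ at the ends of a cheap piece, counting only paths within distance $s$ of the piece. Using every fifth cheap piece, these events involve disjoint regions. By (G) and Harris--FKG, they all fail at $k$ given scales that have $\sqrt m$ cheap pieces with probability at most $(1-c_0)^{k\sqrt{m_1}/5}$. Take $m_1$ large, and use a union bound over the sets of scales and over the vertices of $\gamma$. With probability $1-O(n^{-1})$, all but $|\cJ|/10$ of the scales kept above have an obstacle at some cheap piece, from $y$ to $y'$ say.

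Suppose that $\gamma'$ is disjoint from $\gamma$ and within $20h$ of it on the whole interval. Let $\bar y,\bar y'$ be the vertices of $\gamma'$ at the times of $y,y'$. For small $h$ the obstacle gives
\[
D(\bar y,\bar y')\ge\mu|\bar y-\bar y'|+c_0\sigma(s).
\]
On the other hand, reroute $\gamma'$ through $y$ and $y'$, leaving it a time $\kappa$ before $\bar y$ and rejoining it a time $\kappa$ after $\bar y'$. Since $\gamma'$ is optimal, \eqref{eq:resc} gives
\[
D(\bar y,\bar y')\le D(y,y')+C\big(\kappa^{1/5}+h/\kappa+o(1)\big)\sigma(r).
\]
The lengths $|\bar y-\bar y'|$ and $|y-y'|$ differ by at most $C(hm_2+o(1))\sigma(r)$. Taking $\kappa$ and then $h$ small contradicts the cheapness of the piece.
\end{proof}

\section{Turning the branch point}\label{sec:turn}

\subsection{The construction}
Fix $x$. At a scale $r\in\cJ$, define the \emph{level} $\|y\|=\max\{|t|,|w|-\lambda\}$ and the boxes $B_a=\{\|y\|\le a\}$. By \eqref{eq:growth}, the box $B_{11}$ of one scale lies inside the box $B_1$ of every larger scale.

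We use constants $K,K',\tau,\theta,\varphi$, chosen in this order and independent of $n$:
\begin{itemize}
\item $K\ge\lambda$ is chosen in Lemma \ref{lem:many};
\item $K'\ge10K+10$ is a function of $K$, given by Step 2 of Lemma \ref{lem:free};
\item $\tau\le10^{-4}$ is so small that a $K'$-tame path moves by less than $h/10$ in time $1000\tau$;
\item $\theta\le\tau$ and $\varphi\le h/(100\lambda)$ are chosen last, using Lemma \ref{lem:mobile}.
\end{itemize}

Give each $r\in\cJ$ an independent fair bit $b_r$ and an independent \emph{label}. A label consists of two times $t_\pm\in\pm[6.05,6.95]$ and, for each of them, one or two \emph{centers} in $\{|w|\le\lambda+1\}$. Two centers on the same side must be at least $10h$ apart. The label is uniform among the finitely many choices with times in $\tau\Z$ and centers in $\frac h{10d}\Z^{d-1}$. Put
\[
\cC=\{t_-\le t\le t_+,\ |w|\le\lambda+7\},\qquad J_-=[t_-,t_-+\theta],\qquad J_+=[t_+-\theta,t_+].
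\]
The two parts of the cylinder $\cC$ with times in $J_\pm$ are its \emph{caps}.

Let $\omega^\circ$ be an independent Poisson process. Turn the contents of each cylinder $\cC$ by the angle $b_r\varphi$, in the $(y_2,y_3)$-plane and about the line $x+\R e_1$. Then add the particle $x$, and call the result $\omega$. The process $\omega\setminus x$ is Poisson and independent of the bits and labels. When working at one scale, we rotate the coordinates so as to undo the turns of all larger scales.

Each center $w_0$ defines a \emph{tube} $\{|t-t_\pm|\le100\tau,\ |w-w_0|\le3h\}$. The first and last quarters of the tube, in time, are its \emph{gate boxes}. In a gate box, consider the paths of $\omega^\circ$ that start in its first $\tau$ units of time and end in its last $\tau$ units. Take the one of least excess. Its vertex at the middle time of the box is a \emph{gate}. The gates inside $\cC$ turn with $\cC$.

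Let $\Theta$ be the vector that lists, for each tube, the least excess of a $K'$-tame path of $\omega$ between its two gates. An entry is $\infty$ if there is no such path.

Let $\cB$ be generated by the labels and by $\omega^\circ$ outside all caps. The \emph{state} of a scale consists of $b_r$ and of the particles of $\omega^\circ$ in its caps. Given $\cB$, the states are independent.

\begin{defn}
A scale is \emph{ready} if its gates exist and lie within $2h$ of their centers, and every path of $\omega^\circ$ that lies in a tube, on one side of $J_\pm$, has $\ex\ge g-K$.

A state is \emph{good} if every ball of radius $\log n$ in a cap contains a particle, and every path of $\omega$ in $B_9\setminus B_1$ with both end times in $J_-$, or both in $J_+$, has $\ex\ge g-1$.

A scale is \emph{mobile} if it is ready, its state is good, and $\P(b_r=1\mid\cB,\text{ good},\Theta)\in[1/4,3/4]$ at the observed value of $\Theta$.
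\end{defn}

These properties, and $\Theta$, depend only on the label, the bit and $\omega^\circ\cap(B_9\setminus B_1)$. The next lemma is proved in Section \ref{sec:bend}. An inequality for $\Theta$ refers to each entry.

\begin{lem}\label{lem:mobile}
For every $\delta>0$ one can choose $\theta$ and then $\varphi$ so that, for large $n$ and each $r\in\cJ$,
\[
\P(r\text{ is ready},\ \Theta\le K,\ r\text{ is not mobile})\le\delta.
\]
\end{lem}

Let $\cB'$ be generated by $\cB$, the set of mobile scales, their vectors $\Theta$, and the states of all other scales. Given $\cB'$, the states of the mobile scales are independent. Each is good and has a prescribed $\Theta$, and its bit has mean in $[1/4,3/4]$.

\begin{lem}\label{lem:cancel}
Let $s_1,\dots,s_k$ be independent, let $b_j=b_j(s_j)\in\{0,1\}$ have mean in $[1/4,3/4]$, and let $H(s_1,\dots,s_k)$ be bounded. Call $j$ \emph{free} at $s$ if the function $H(\cdot,\dots,\cdot,s_{j+1},\dots,s_k)$ is almost surely independent of its $j$-th argument. Let $N(s)$ be the number of free indices, and $\rho^2=1-\frac38(1-\cos\varphi)$. Then
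\[
\big|\E\,e^{i\varphi\sum_jb_j}H\big|\le\E\,|H|\rho^{N}.
\]
\end{lem}

\begin{proof}
Use induction on $k$. If $H$ does not depend on $s_k$, the expectation factorizes and $|\E e^{i\varphi b_k}|\le\rho$. Otherwise, condition on $s_k$ and use the triangle inequality.
\end{proof}

Let $\mathbf m(\omega)$ be the vector of the integer parts of $F(\omega)$, $G(\omega)$, $F(\omega\setminus x)$ and $G(\omega\setminus x)$. For each possible value $\mathbf m$, apply Lemma \ref{lem:cancel}, conditionally on $\cB'$, to the mobile scales in increasing order and to
\[
H_{\mathbf m}=e^{-i\varphi\sum_rb_r}\,(V_2+iV_3)(x,\omega)\,\mathbf 1\{\mathbf m(\omega)=\mathbf m\}.
\]
Sum over $\mathbf m$, integrate over $x$, and use the Mecke formula. This gives
\begin{equation}\label{eq:cancel}
\Big|\E\sum_{x\in\omega}V_2(x,\omega)\Big|\le\E\sum_{x\in\omega}|V(x,\omega)|\,\rho^{N(x)},
\end{equation}
where $N(x)$ is the number of mobile scales that are free for $H_{\mathbf m(\omega)}$. In \eqref{eq:cancel}, $\omega$ is again a Poisson process, independent of the bits and labels. It remains to show that $N(x)\ge cL$ at the branch points.

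\subsection{Shielded scales}
Let $x$ be a branch point, and let $\gamma^-,\gamma^+$ be the parts of $\gamma$ before and after $x$. Put $\mathcal Y=\{7.4\le\|y\|\le8.1\}$.

\begin{defn}
A scale $r\in\cJ$ is \emph{shielded} if the following conditions hold.
\begin{enumerate}[(S1)]
\item Property (a) of Lemma \ref{lem:branch} holds. For $|t-t_\pm|\le100\tau$, the set $\Gamma$ consists of one \emph{strand} for each center, lying within $h$ of that center. A strand is a piece of $\gamma$, of $\gamma'$, or of both.
\item Every path in $B_9\setminus B_1$ has $\ex\ge g-K$. This holds in $\omega$ and in the two configurations obtained from it by turning $\{|w|\le\lambda+7\}$ by $\pm\varphi$.
\item Any two particles with levels in $[3/2,9/2]$, the second at least one unit of time after the first, are joined by a path in $B_5\setminus B_1$ with $\ex\le K$.
\item Among the paths that avoid $B_1$, those from $\mathcal Y$ to $\mathcal Y$ have $\ex\ge-3K$. Those from the start of $\gamma$ to $\mathcal Y$ have $\ex\ge\ex(\gamma^-)-2K$, and those from $\mathcal Y$ to the end of $\gamma$ have $\ex\ge\ex(\gamma^+)-2K$. The same holds for $\gamma'$.
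\item No $K'$-tame path of $\omega\setminus\Gamma$ in $B_9\setminus B_5$ has duration at least $\tau$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:many}
There are $K$ and $c>0$, independent of $\theta$ and $\varphi$, such that with probability $1-O(n^{-c})$ every branch point has at least $cL$ shielded scales.
\end{lem}

\begin{proof}
Let (S3$'$) be the version of (S3) with levels in $[3/2,21/2]$ and paths in $B_{11}\setminus B_1$. For fixed $x$, the probability that (S2), (S3)\ or (S3$'$) fails tends to zero as $K\to\infty$, uniformly in $r$ and $\varphi$. For (S2) this is \eqref{eq:resc}, because all three configurations are Poisson.

For (S3), join the two particles by a Lipschitz curve $t\mapsto w(t)$ with levels in $[5/4,19/4]$. To do so, move radially to the sphere $|w|=\lambda+3/2$, travel along it, and move radially again. Cut the curve into short pieces and replace each piece by a geodesic. By \eqref{eq:resc}, the resulting path stays close to the curve and has bounded excess. The same works for (S3$'$).

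The shells $B_{11}\setminus B_1$ are disjoint. So for large $K$, these conditions fail at more than $|\cJ|/4$ scales with probability $O(n^{-d-2})$.

Property (a) and (S3$'$) imply (S4). For example, take a path from the start of $\gamma$ to a particle of $\mathcal Y$. Extend it by (S3$'$) to the vertex of $\gamma$ at $t=10$, and then along $\gamma$. Since $\gamma$ is optimal, the original path has $\ex\ge\ex(\gamma^-)-\lambda-K$. The other two bounds follow in the same way, using also the vertex at $t=-10$.

When (a) and (b) hold, some label satisfies (S1). The labels are independent of each other and of $\omega$. So with probability $1-O(n^{-c})$, at least $c_1L$ scales satisfy (S1)--(S4).

Now condition on the geodesics, the choice of $x$, the bits and the labels. Reveal the shells from the outside in. Let $R_r$ be the event that (S1)--(S4) hold at scale $r$, and $R'_r$ the event that $r$ is shielded. Both are determined outside $B_1$.

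Condition further on all particles outside $B_1\cup(B_9\setminus B_5)$. By (G), the law of $\omega\setminus\Gamma$ in $B_9\setminus B_5$ has a decreasing density with respect to the Poisson law. The event $R_r$ is decreasing in these particles. By Harris--FKG and Lemma \ref{lem:barrier}, the conditional probability of $R_r'$ is at least $c_2$ times that of $R_r$. Thus $\exp(\frac{c_2}2\mathbf 1_{R_r}-\mathbf 1_{R_r'})$ has conditional mean at most one, given what was revealed at the larger scales. Multiplying over $r$ and applying Markov's inequality finishes the proof.
\end{proof}

\begin{lem}\label{lem:free}
Let $n$ be large, and suppose that $\omega$ and $\omega^\circ$ satisfy $\cO_n$. Then every shielded scale is ready and has $\Theta\le K$. If it is also mobile, it is free for $H_{\mathbf m(\omega)}$.
\end{lem}

\begin{proof}
\emph{Step 0: the gates lie on $\Gamma$.} In a gate box, the strand gives a crossing with $\ex\le\lambda$. By (S2), the optimal crossing is therefore $K'$-tame. By (S5), it meets the strand both before and after the middle time. By uniqueness of geodesics it follows the strand in between. So the gate is on the strand. It follows that the scale is ready, and that each entry of $\Theta$ is at most the excess of the strand between its gates, hence at most $K$.

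Assume now that $r$ is mobile. Keep the larger scales fixed. Give the smaller mobile scales arbitrary good states, and give $r$ an arbitrary good state with the prescribed $\Theta$. Call the result $\zeta$, and let $\zeta'$ differ from $\zeta$ only in the state of $r$. We must show that $H_{\mathbf m(\omega)}(\zeta)=H_{\mathbf m(\omega)}(\zeta')$. Both sides vanish unless, after possibly exchanging the two,
\[
\mathbf m(\zeta)=\mathbf m(\omega).
\]
So we assume this. We turn $\Gamma$ together with $\cC$, and continue to call it $\Gamma$ away from the caps and from $B_1$. Neither configuration has an empty ball of radius $C\log n$ near $B_{11}$. So the edges of their geodesics there have length $O(\log n)$, and we consider only such paths. Put $K_1=4K+4$.

\emph{Step 1: lower bounds.} In $\zeta$ and in $\zeta'$, every path in $B_9\setminus B_1$ has
\begin{equation}\label{eq:shell}
\ex\ge g-K_1.
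\end{equation}
Indeed, cut it at its first and last visits to the times $J_-$, and cut the two outer parts likewise for $J_+$. This leaves at most three parts covered by goodness, at most four covered by (S2), and a bounded number of single edges.

Next, every path in $B_3$ whose ends have levels in $[1.9,2.6]$ has $\ex\ge-K_1$. In $\zeta$, use (S3) to insert such a path in place of the part of $\gamma$ with $|t|\le4$. Between gates, use the paths that attain $\Theta$. The result costs at least $F(\zeta)\ge F(\omega)-1$, so the inserted path has $\ex\ge-\lambda-2K-o(1)$. The bound also holds in $\zeta'$, where the contents of $B_3$ are only turned.

\emph{Step 2: competing geodesics are tame.} Let $\pi$ be the geodesic for $F$ in $\zeta$ or in $\zeta'$, with or without $x$. Suppose that $\ex(\pi)\le\ex(\gamma)+1$ and that $\pi$ meets $\cC$. Consider its portion from just before its first vertex in $B_8$ to just after its last one. By (S4), this portion has $\ex\le4K+1$.

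Cut the portion into pieces as follows. It starts with an \emph{outer} piece. An outer piece lasts until the level is at most $7.5$, and is followed by a \emph{middle} piece. A middle piece lasts until the level is above $8$ or below $2$, and is followed by an outer or an \emph{inner} piece, respectively. An inner piece lasts until the level is at least $2.5$, and is followed by a middle piece.

Outer pieces avoid $\cC$. By (S4) and Step 1, outer and inner pieces have $\ex\ge-K_1$. Middle pieces satisfy \eqref{eq:shell} and have $|\Delta t|+|\Delta w|\ge1/3$.

For $a>0$ and $\Delta t\ge0$ we have $g\ge a|\Delta w|-a^2\Delta t/\mu$. For $\Delta t<0$, both $\ex$ and $g$ are at least $\mu r|\Delta t|/\sigma(r)$, and $g\ge\mu W(r)|\Delta w|/\sigma(r)$. The last two coefficients tend to infinity. Take $a=6K_1$. There is then $C_1=C_1(K)$ such that
\[
\ex\ge K_1-C_1\Delta t\ \text{ for middle pieces},\qquad\ex\ge-K_1-C_1\Delta t\ \text{ for the others}.
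\]
The two kinds alternate, so every run of consecutive pieces has $\ex\ge-K_1-17C_1$. Since the total excess is bounded, every subpath with ends on middle pieces has excess at most $C(K)$. In particular, time cannot decrease by more than $o(1)$ between two such vertices. By \eqref{eq:shell}, the middle pieces are $K'$-tame for some $K'=K'(K)$.

\emph{Step 3: they pass through the gates.} We first note the following consequence of (S5).
\begin{itemize}
\item[($*$)] A subpath of a middle piece meets $\Gamma$ if it has duration at least $4\tau$ and lies in $B_9\setminus B_5$, either outside $\cC$ or within $\{|w|\le\lambda+6.5\}$.
\end{itemize}
Indeed, a part of it of duration at least $\tau$ avoids the times $J_\pm$, and that part is a turned copy of a tame path of $\omega$.

The first middle piece that reaches $\cC$ must descend from level $7.5$ to level $7.1$. This takes time at least $4\tau$, so it meets $\Gamma$ on the way. At that vertex $|w|\le\lambda$. Since time does not decrease and $\cC$ is still ahead, we also have $t<-7$.

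From there until its next outer piece, $\pi$ stays in $\{|w|<\lambda+6\}$. Otherwise, the preceding $4\tau$ units of time would be spent in $\{\lambda+5<|w|\le\lambda+6.5\}$, away from $\Gamma$, contradicting ($*$). So $\pi$ enters $\cC$ through one end, leaves through the other, and never returns.

By ($*$), $\pi$ meets $\Gamma$ in every time interval of length $5\tau$ within $5.1\le|t|\le7$. For $|t-t_\pm|\le100\tau$, it moves too little to meet two different strands. In each gate box of the strand that it meets, it meets the strand before and after the gate. In between it coincides with the strand, which is the unique geodesic of $\omega$ between those vertices and is available to $\pi$.

Thus $\pi$ consists of five parts:
\begin{itemize}
\item a path outside $\cC$;
\item a $K'$-tame path between the gates of a tube at $t_-$;
\item a path inside $\cC$ that avoids the caps;
\item a $K'$-tame path between the gates of a tube at $t_+$;
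\item a path outside $\cC$.
\end{itemize}

\emph{Step 4: conclusion.} Transport $\pi$ to the other configuration. Keep the first and last parts, turn the third, and replace the other two by paths that attain $\Theta$. Since $\Theta$ is the same in both configurations, the cost does not increase. A path that avoids $\cC$ needs no change.

We have $F(\omega\setminus x)\le F(\omega)+C\log^\alpha n$ and $\mathbf m(\zeta)=\mathbf m(\omega)$. So the geodesics for $F$ in $\zeta$ and in $\zeta\setminus x$ satisfy $\ex\le\ex(\gamma)+1$. Transporting them gives $F(\zeta')\le F(\zeta)$ and $F(\zeta'\setminus x)\le F(\zeta\setminus x)$. The geodesics of $\zeta'$ and $\zeta'\setminus x$ then satisfy the same excess bound, and transporting them back gives equality. The same holds for $G$.

So all four passage times are unchanged. By almost sure uniqueness, transport takes geodesics to geodesics, and it turns their edges at $x$ by $(b_r'-b_r)\varphi$. Hence $V$ is turned by this angle and $H_{\mathbf m(\omega)}$ is unchanged.
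\end{proof}

\begin{proof}[Proof of Proposition \ref{ppn:key}]
Take $K$ and $c$ from Lemma \ref{lem:many}. For fixed $x$, the events in Lemma \ref{lem:mobile} are independent for different $r\in\cJ$. Choose $\delta$ in that lemma so small that more than $cL/2$ of them occur with probability $O(n^{-d-2})$. This fixes $\theta$ and $\varphi$, and hence $\rho<1$.

By Lemmas \ref{lem:many} and \ref{lem:free}, with probability $1-O(n^{-c})$ every branch point has $N(x)\ge cL/2$. There are at most two branch points, and $|V|\le C\log^{2\alpha}n$ on $\cO_n$. So \eqref{eq:cancel} is at most $C(\rho^{cL/2}+n^{-c})\log^{2\alpha}n$, which is polynomially small.
\end{proof}

\section{Bending a geodesic}\label{sec:bend}

It remains to prove Lemma \ref{lem:mobile}. We show that a gentle shear inside a cap changes the cost between the gates at a nonzero rate. The effect of a small turn can then be compensated exactly.

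\begin{proof}[Proof of Lemma \ref{lem:mobile}]
\emph{Step 1: reduction to one tube.} By \eqref{eq:resc}, the state is good with probability tending to one as $\theta\to0$, uniformly in $\varphi$. Suppose that the probability in the definition of a mobile scale lies outside $[1/4,3/4]$. Then the average of the two densities of $(\Theta,\text{good})$, given $b_r=0$ and given $b_r=1$, is at most their difference. It therefore suffices to show that the laws of $\Theta$ given $(\cB,b_r=0)$ and given $(\cB,b_r=1)$, restricted to $\{\Theta\le K\}$, are close in total variation, on average over the event that $r$ is ready.

Given $\cB$ and $b_r$, the entries of $\Theta$ are independent, because a tame path between two gates stays in their tube. So we may consider a single tube. We take it at $t_-$, the other side being symmetric, and write $J=J_-$. Below, ``with high probability'' means outside an event whose probability can be made arbitrarily small. We always work on the event that $r$ is ready.

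\emph{Step 2: a family of deformations.} Let $J^1,J^2$ be the two halves of $J$. Divide each half into seven equal parts, and let $I^i$ be the middle part of $J^i$. Let $\psi$ be the continuous function that vanishes before $I^1$, has slope $1$ on $I^1$ and slope $-1$ on $I^2$, and is constant elsewhere. Let $\vartheta$ go linearly from $0$ to $1$ across $J$ and be constant elsewhere.

The map $\Psi_{\phi,s}$ translates the hyperplane at time $t$ by $s\psi(t)W(r)e_2$ and then turns it by the angle $\phi\,\vartheta(t)$. It preserves volume, fixes the half-space before $J$, and turns the half-space after $J$ rigidly. Let $f(\phi,s)$ be the minimum of $K+1$ and of $\ex(\Psi_{\phi,s}\pi)$, over all paths $\pi$ of $\omega^\circ$ in the tube that join the gates.

Fix $s\in[-1,1]$ and $b\in\{0,1\}$. Given $\omega^\circ$ outside the times $J$, the least excess of a $K'$-tame path between the gates in $\Psi_{b\varphi,s}\omega^\circ$ has the law of $\Theta$ given $b_r=b$. For small $\theta$, with high probability all paths with both ends in $J\cap B_9$ have $\ex\ge g-1$, by \eqref{eq:resc}. Cut a path in the deformed tube at its first and last visits to $J$. Readiness then gives $\ex\ge g-2K-2$, so every such path with $\ex\le K+1$ is $K'$-tame. Hence the least tame excess equals $f(b\varphi,s)$ whenever either is at most $K$.

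This fixes $\theta$. It now suffices to compare the laws of $f(0,s)$ and $f(\varphi,s)$, restricted to $(-\infty,K]$, for a fixed $\omega^\circ$ and $s$ uniform in $[-1,1]$.

Only paths of cost $O(r)$ matter for $f$. For an edge with vector $\Delta$, the second derivative of its deformed cost, in $\phi$ or in $s$, is at most $C(\theta)|\Delta|^\alpha W(r)^2/r^2$. Since $W(r)^2=r\sigma(r)$, the function $f$ is semiconcave in each variable on $[-2,2]^2$, with a constant independent of $n$. With high probability it is bounded below at the four corners, by \eqref{eq:resc}. It is then bounded on the square, and Lipschitz on $[-1,1]^2$. In particular,
\begin{equation}\label{eq:close}
|f(\varphi,s)-f(0,s)|\le C\varphi,
\end{equation}
and the $s$-derivatives of both functions have total variation at most $C$.

\emph{Step 3: the derivative in $s$ is rarely small.} For a path $\pi$, put
\[
\Sigma^i_{jk}(\pi)=\sum_{\text{edges within }I^i}\alpha|\Delta|^{\alpha-2}\Delta_j\Delta_k,\qquad M^i(\pi)=\Sigma^i_{12}(\pi)/W(r).
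\]
Suppose that $f(0,s)<K+1$, that the derivative exists at $s$, and that the optimal path $\pi$ in $\Psi_{0,s}\omega^\circ$ is tame. Then
\[
\partial_sf(0,s)=M^1(\pi)-M^2(\pi)+o(1).
\]
The error comes from the edges that cross the ends of $I^1$ and $I^2$, whose total cost is $O(\sigma(r))$. We claim that, uniformly in $s$ and for small $\kappa$,
\begin{equation}\label{eq:trans}
\P\big(\pi\text{ is $K'$-tame},\ |M^1(\pi)-M^2(\pi)|\le\kappa\big)\le C(\theta)\kappa+o(1).
\end{equation}

Let $K''$ be a sufficiently large constant, depending on $K'$. A \emph{highway} in $J^i$ is a $K'$-tame path in $\{t\in J^i,\ |w|\le\lambda+2\}$, from the first part of $J^i$ to the seventh, with the following two properties.
\begin{itemize}
\item It meets every $K''$-tame path of duration at least $\theta/100$ that lies in parts two to six and in $\{|w|\le\lambda+3\}$.
\item Between any two of its vertices, it is the cheapest $K''$-tame path in $J^i$.
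\end{itemize}
Condition on $\pi$ and on the particles outside $J$. As in (G), the remaining particles form a Poisson process conditioned on a decreasing event. By Harris--FKG and Lemma \ref{lem:barrier}, with conditional probability at least $c(\theta)$ the path $\pi$ contains a highway in each half.

Two highways in $J^i$ meet in parts three and five, so they coincide in $I^i$. Thus the value $M^i$ of a highway depends only on the particles in $J^i$, and the two values are independent. So \eqref{eq:trans} follows once we show that, uniformly in $a\in\R$,
\begin{equation}\label{eq:atom}
\P(J^1\text{ has a highway with }|M^1-a|\le\kappa)\le C(\theta)\kappa+o(1).
\end{equation}

For $u\in[0,1]$, rotate the whole process by the angle $uW(r)/r$ in the $(y_1,y_2)$-plane, about the point of the axis at the middle of $J^1$. This preserves its law. It changes $t$ by $o(1)$, $w$ by at most $\theta$, and the excesses of a tame path by a bounded amount. So highways for two values $u,u'$, seen in a common frame, again coincide in $I^1$. By the transformation rule for the tensor $\Sigma^1$, their values of $M^1$ differ by
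\begin{equation}\label{eq:rot}
|u-u'|\,\big|\Sigma^1_{11}-\Sigma^1_{22}\big|/r+o(1).
\end{equation}

We next bound $\Sigma^1_{11}-\Sigma^1_{22}$ from below. Let $\ell=\theta r/14$ be the length of $I^1$. The part of a tame path within $I^1$ costs $\mu\ell+o(r)$. Apply the volume-preserving map $\operatorname{diag}(1+\nu,(1+\nu)^{-1},1,\dots,1)$, for a small constant $\nu>0$. The image process is Poisson. So, outside an event of probability $o(1)$, every path of this kind has an image of cost at least $(1+\nu)\mu\ell-o(r)$. By Taylor's formula, that cost is at most
\[
\mu\ell+\nu(\Sigma^1_{11}-\Sigma^1_{22})+C\nu^2\ell+o(r).
\]
Hence $\Sigma^1_{11}-\Sigma^1_{22}\ge\mu\ell/2$.

By \eqref{eq:rot}, the set of $u$ for which the rotated process satisfies the event in \eqref{eq:atom}, and is not exceptional in the sense just described, has diameter at most $C(\theta)\kappa+o(1)$. Averaging over $u$ proves \eqref{eq:atom}, and with it \eqref{eq:trans}.

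\emph{Step 4: comparing the two laws.} Let $\delta'>0$ be small. By Steps 2 and 3 we can choose $\kappa$ so that, with high probability, the set
\[
\{s:\ f(0,s)\le K+1/2,\ |\partial_sf(0,s)|\le2\kappa\}
\]
has small measure. Divide $[-1,1]$ into intervals of length $\iota$. Discard those on which $\partial_sf(0,\cdot)$ or $\partial_sf(\varphi,\cdot)$ oscillates by more than $\delta'\kappa$. Their total length is at most $C\iota/(\delta'\kappa)$, which is small for small $\iota$.

Among the other intervals, only those on which one of the two functions takes a value at most $K$ matter. On these, $f(0,\cdot)\le K+1/2$ when $\iota$ and $\varphi$ are small. Discard also those that contain a point where $|\partial_sf(0,s)|<\kappa$. They lie in the small set above.

Finally, take $C\varphi\le\delta'\kappa\iota$ in \eqref{eq:close}. On each remaining interval, both functions are monotone, their slopes agree up to a factor $1+O(\delta')$, and their images differ by a fraction $O(\delta')$ of their length. So the two images of Lebesgue measure on the interval differ by $O(\delta'\iota)$ in total variation. Summing over the intervals completes the proof.
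\end{proof}

\end{document}
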